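\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Div}{\mathrm{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The volume of totally real minimal submanifolds]{The Volume of Totally Real Minimal Submanifolds of Complex Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the totally geodesic $\RP^m$ has the least volume among all closed $m$-dimensional totally real minimal submanifolds of $\CP^n$. In particular, $\RP^n$ is the unique minimal Lagrangian submanifold of least volume, in every dimension and with no topological hypothesis. We also obtain sharp bounds in geodesic balls and for the heat kernel, as well as an explicit volume gap in the Lagrangian case.
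\end{abstract}
\maketitle

\section{Introduction}

In \cite{Chen}, B.-Y. Chen showed that a closed $m$-dimensional minimal submanifold of $\CP^n$ has volume at least $\frac{1}{2\pi}|\Sph^{m+1}|$. Here $\CP^n$ carries the Fubini-Study metric of holomorphic sectional curvature $4$ and $|\cdot|$ denotes volume. This bound is attained by the complex linear subspaces. At the opposite extreme from these lie the \emph{totally real} (also called \emph{isotropic}) submanifolds, those on which the K\"ahler form vanishes. When $m=n$ they are called \emph{Lagrangian}. The basic minimal example is the totally geodesic $\RP^m$, whose volume
$$
|\RP^m|=\tfrac12|\Sph^m|
$$
exceeds Chen's bound by a factor asymptotic to $\sqrt{\pi m/2}$. It is natural to ask whether any totally real minimal submanifold is smaller.

Several partial answers are known. By a theorem of Kleiner and Oh \cite{Oh}, $\RP^n$ minimizes volume in its Hamiltonian isotopy class. Goldstein \cite{Goldstein} extended this to lower dimensions and showed that, for even $m$, $\RP^m$ minimizes volume among the isotropic submanifolds in its $\mathbb{Z}_2$-homology class. These results use integral geometry, and need a topological or symplectic hypothesis to force intersections. For Lagrangian surfaces in $\CP^2$, a complete answer follows from a Willmore-type inequality of Montiel-Urbano \cite{MU}.

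We answer the question for all $m$ and $n$.

\begin{thm}\label{MainThm}
Let $f:M\to\CP^n$ be a totally real minimal immersion of a closed connected $m$-dimensional manifold. If a point of $\CP^n$ has $k\geq1$ preimages, then
$$
|M|\geq k|\RP^m|.
$$
Equality occurs exactly when $f$ is a covering of a totally geodesic $\RP^m$.
\end{thm}

\begin{rem}
In particular, $f$ is an embedding whenever $|M|<|\Sph^m|$. Neither hypothesis on $f$ can be dropped. When $m$ is even, $\CP^{m/2}$ is minimal and smaller than $\RP^m$, and for every $m\leq n$ there are totally real tori of arbitrarily small volume.
\end{rem}

The inequality is the case $R=\frac\pi2$ of a local one. Denote by $B_R(p)$ the open geodesic ball of $\CP^n$ and by
$$
V_m(R)=|\Sph^{m-1}|\int_0^R\sin^{m-1}t\,dt
$$
the volume of a geodesic ball of radius $R\leq \frac\pi2$ in $\RP^m$.

\begin{thm}\label{LocalThm}
Let $0<R\leq\frac\pi2$ and let $f:M\to\CP^n$ be a totally real minimal immersion of a compact $m$-dimensional manifold with $f(\partial M)\cap B_R(p)=\emptyset$. If $p$ has $k$ preimages, then
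$$
|f^{-1}(B_R(p))|\geq kV_m(R).
$$
\end{thm}

Thus totally real minimal submanifolds obey the area bound of a space of constant curvature $1$, although the sectional curvature of $\CP^n$ reaches $4$.

Theorem \ref{MainThm} also bounds the density of cones. A submanifold of $\Sph^{2n+1}$ is \emph{horizontal} if it is orthogonal to the Hopf circles. The link of a special Lagrangian cone in $\mathbb{C}^{n+1}$ with an isolated singularity is horizontal and minimal.

\begin{cor}\label{ConeCor}
If a closed $m$-dimensional horizontal minimal submanifold $\Lambda\subset\Sph^{2n+1}$ meets some Hopf circle in $k$ points, then the cone over $\Lambda$ has density
$$
\frac{|\Lambda|}{|\Sph^m|}\geq\frac k2.
$$
In particular, this holds when $\Lambda$ is invariant under multiplication by $e^{2\pi i/k}$.
\end{cor}

\begin{rem}
For even $k$, the union of the spheres $e^{2\pi ij/k}\Sph^m$, $1\leq j\leq \frac k2$, gives equality. There is no such bound without horizontality, as the Clifford torus in $\Sph^3$ contains entire Hopf circles.
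\end{rem}

Cheng-Li-Yau \cite{CLY} compared the heat kernel of a minimal submanifold of a sphere with that of a great sphere, and deduced a gap above the least volume. Both results have analogs in our setting. Write the heat kernel of $\RP^m$, at two points a distance $r$ apart, as $P_m(t,\cos^2r)$.

\begin{thm}\label{HeatThm}
If $f:M\to \CP^n$ is as in Theorem \ref{MainThm}, then the heat kernel of $M$ satisfies
$$
H_M(t,x,y)\leq P_m\big(t,\cos^2\dist(f(x),f(y))\big).
$$
\end{thm}

\begin{thm}\label{GapThm}
Let $f:M\to\CP^n$, $n\geq 2$, be a Lagrangian minimal immersion of a closed connected manifold. If $f$ is not totally geodesic, then
$$
\frac{|M|}{|\RP^n|}\geq1+\frac{(n-1)^2}{n(n+3)(n^2+5n-2)}.
$$
If, in addition, no non-zero Killing field of $\CP^n$ is everywhere tangent to $f$, then $|M|>\frac{19}{18}|\RP^n|$.
\end{thm}

Unlike the preceding results, Theorem \ref{GapThm} is not expected to be sharp, and we do not determine the second smallest volume. The Clifford torus in $\CP^2$ has area $\frac{2\pi}{3\sqrt3}|\RP^2|$, which suggests the following.

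\begin{ques}
Does every closed minimal Lagrangian submanifold of $\CP^n$ that is not totally geodesic have volume at least $\frac{2\pi}{3\sqrt3}|\RP^n|$?
\end{ques}

\section{Geometric background}

We fix our conventions and recall the correspondence between totally real and horizontal immersions.

\subsection{The Hopf fibration}

Let $\langle z,z'\rangle=\sum_j z_j\bar z'_j$ be the Hermitian product of $\mathbb{C}^{n+1}$, whose real part is the Euclidean metric. The Hopf fibration
$$
\Pi:\Sph^{2n+1}\to\CP^n,\qquad \Pi(z)=[z],
$$
is a Riemannian submersion. Its horizontal distribution is the kernel of the one-form $\theta=\Re\langle dz,iz\rangle$, and $d\theta$ is a non-zero constant multiple of the pullback of the K\"ahler form.

For a unit vector $\zeta$ and $p=[\zeta]$, consider the smooth function
$$
U_p([z])=|\langle z,\zeta\rangle|^2=\cos^2\dist([z],p).
$$
Its gradient in $\CP^n$ satisfies
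\begin{equation}\label{AmbientGradEqn}
|\overline\nabla U_p|^2=4U_p(1-U_p).
\end{equation}
If $T\subset T_p\CP^n$ is an $m$-dimensional subspace on which the K\"ahler form vanishes, then $\exp_p(T)$ is a totally geodesic $\RP^m$ of constant curvature $1$.

\subsection{Horizontal lifts}

The next lemma is due to Reckziegel \cite{Reckziegel}. We include the short proof.

\begin{lem}\label{LiftLem}
An immersion $f:M^m\to\CP^n$ is totally real if and only if it is locally of the form $\Pi\circ z$ for a horizontal immersion $z$. In this case $z$ and $f$ induce the same metric, and the following hold:
\begin{enumerate}
\item If $e_1,\ldots,e_m$ is an orthonormal frame of $M$ and $E_j=dz(e_j)$, then the vectors $z,E_1,\ldots,E_m$ are orthonormal for the Hermitian product;
\item $f$ is minimal if and only if $z$ is minimal, that is, $\Delta z=-mz$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde z$ be any local lift of $f$. The form $\tilde z^*\theta$ is closed exactly when $f$ is totally real. In that case we may locally write $\tilde z^*\theta=d\chi$, and $z=e^{-i\chi}\tilde z$ is horizontal. Conversely, $z^*\theta=0$ implies $z^*d\theta=0$. The metrics agree because $\Pi$ is a Riemannian submersion.

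We have $\langle E_j,z\rangle=0$ since $|z|=1$ and $z$ is horizontal. Moreover, $\Re\langle E_j,E_l\rangle=\delta_{jl}$, while $\Im\langle E_j,E_l\rangle=0$ since $z^*d\theta=0$. This proves (1).

Differentiating $\Re\langle dz,iz\rangle=0$ gives
$$
\Re\langle\nabla^2z(e_j,e_l),iz\rangle=-\Re\langle E_l,iE_j\rangle=0,
$$
so the second fundamental form of $z$ is horizontal. By O'Neill's formula it projects to the second fundamental form of $f$, and (2) follows.
\end{proof}

\section{Totally real minimal submanifolds of $\CP^n$}

\subsection{Distance to a point}

Fix a totally real minimal immersion $f:M^m\to\CP^n$ and a point $p=[\zeta]$, and set $u=U_p\circ f$. In the notation of Lemma \ref{LiftLem}, let
$$
w=\langle z,\zeta\rangle\quad\mbox{and}\quad a_j=\langle E_j,\zeta\rangle=dw(e_j),
$$
so that $u=|w|^2$. We introduce two further functions,
\begin{equation}\label{svEqn}
s=1-|w|^2-\sum_{j=1}^m|a_j|^2\quad\mbox{and}\quad v=\sum_{j=1}^m\big(\Im(\bar wa_j)\big)^2.
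\end{equation}
They do not depend on the lift or on the frame, so they are smooth functions on $M$. Clearly $v\geq0$, and Lemma \ref{LiftLem}(1) together with Bessel's inequality gives $s\geq0$.

\begin{prop}\label{IdentityProp}
The function $u$ satisfies
\begin{align*}
\Delta u&=2-2(m+1)u-2s,\\
|\nabla u|^2&=4u(1-u)-4us-4v.
\end{align*}
\end{prop}

\begin{proof}
By Lemma \ref{LiftLem}(2), $\Delta w=-mw$. Hence,
$$
\Delta u=2\Re(\bar w\Delta w)+2\sum_j|a_j|^2=-2mu+2(1-u-s).
$$
Likewise, $du(e_j)=2\Re(\bar wa_j)$, and so
$$
|\nabla u|^2=4\sum_j|\bar wa_j|^2-4v=4u(1-u-s)-4v. \qedhere
$$
\end{proof}

For a function $\psi$ of one variable, define
$$
\mathcal{D}\psi(u)=4u(1-u)\psi'(u)+2\big(1-(m+1)u\big)\psi(u).
$$
In terms of the variable $r$, where $u=\cos^2r$, this reads
\begin{equation}\label{RadialEqn}
\mathcal{D}\psi=\frac{1}{\sin^{m-1}r}\frac{d}{dr}\big(-2\psi\,\sin^mr\cos r\big).
\end{equation}
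In other words, $\mathcal{D}(\phi')$ is the Laplacian of the radial function $\phi(\cos^2r)$ on $\RP^m$. Expanding $\Div(\psi(u)\nabla u)=\psi\Delta u+\psi'|\nabla u|^2$ yields the following comparison.

\begin{cor}\label{DivCor}
At points where $\psi$ is $C^1$ near the value of $u$,
\begin{equation}\label{DivEqn}
\Div\big(\psi(u)\nabla u\big)=\mathcal{D}\psi(u)-\mathcal{E}_\psi,\qquad
\mathcal{E}_\psi=2(\psi+2u\psi')s+4\psi'v.
\end{equation}
In particular, $\mathcal{E}_\psi\geq0$ when $\psi\geq0$ and $\psi'\geq0$.
\end{cor}

\subsection{Eigenfunctions of minimal Lagrangians}

Suppose now that $m=n$ and $M$ is connected. Let $\mathfrak{g}$ be the space of Killing fields of $\CP^n$ that are everywhere tangent to $f$. The first part of the next proposition is well known -- see, for instance, \cite{Joyce, LeWang}.

\begin{prop}\label{MultProp}
The space of solutions of $\Delta\mu=-2(n+1)\mu$ on $M$ has dimension at least $n(n+2)-\dim\mathfrak{g}$. If $n\geq2$ and $f$ is not totally geodesic, then
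$$
\dim\mathfrak{g}\leq\tfrac12n(n+1)-(n-1).
$$
\end{prop}

\begin{proof}
The Killing fields of $\CP^n$ are the fields $X_A=d\Pi(iAz)$, where $A$ runs over the $n(n+2)$-dimensional space of trace-free Hermitian matrices. Set $\mu_A=\langle Az,z\rangle$. As $z,E_1,\ldots,E_n$ is a unitary basis,
$$
\Delta\mu_A=-2n\mu_A+2\sum_j\langle AE_j,E_j\rangle=-2(n+1)\mu_A.
$$
If $\mu_A$ vanishes identically, then $0=d\mu_A(e_j)=2\Re\langle Az,E_j\rangle$. The horizontal part of $iAz$ is $\sum_ji\langle Az,E_j\rangle E_j$, which is then a real combination of the $E_j$. Hence $X_A\in\mathfrak{g}$, and the first claim follows.

For the second claim, pick $x_0\in M$ at which the second fundamental form $\mathbf{A}$ is non-zero, and let $T=df(T_{x_0}M)$. Denote the metric and complex structure of $\CP^n$ by $g$ and $J$. As $f$ is Lagrangian, $g(\mathbf{A}(\cdot,\cdot),J\cdot)$ is totally symmetric, so
$$
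\sigma(V)=g(\mathbf{A}(V,V),JV)
$$
is a non-zero cubic form on $T$. Let $K$ be the identity component of its stabilizer in $O(T)$.

The elements of $\mathfrak{g}$ that vanish at $f(x_0)$ form a subspace $\mathfrak{g}_0$ of codimension at most $n$. The flow of such an element consists of holomorphic isometries preserving the germ of $f$ at $x_0$. Their differentials therefore preserve $T$ and $\sigma$. They are also complex linear, so they are determined by their restrictions to $T$. As a Killing field is determined by its one-jet at a point, $\dim\mathfrak{g}_0\leq\dim K$.

Since $\sigma$ is odd and non-zero, $K$ is not transitive on the unit sphere of $T$. A principal orbit in this sphere thus has dimension at most $n-2$. The group $K$ acts effectively and isometrically on such an orbit, so $\dim K\leq\frac12(n-1)(n-2)$. Hence,
$$
\dim\mathfrak{g}\leq n+\tfrac12(n-1)(n-2)=\tfrac12n(n+1)-(n-1).\qedhere
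$$
\end{proof}

\section{Lower bounds for volume and rigidity}

\subsection{A formula for the excess volume}

We apply the divergence theorem to the radial vector field of divergence one on a ball of $\RP^m$. This is the usual way to bound the area of minimal submanifolds of space forms; see \cite{NaffZhu} and the references there. For $0<R\leq\frac\pi2$, define $\psi_R$ on $(\cos^2R,1)$ by
\begin{equation}\label{PsiEqn}
\psi_R(\cos^2r)=\frac{1}{2\sin^mr\cos r}\int_r^R\sin^{m-1}t\,dt.
\end{equation}
By Lemma \ref{PsiLem}, $\mathcal{D}\psi_R=1$, and both $\psi_R$ and $\psi_R'$ are positive.

\begin{prop}\label{ExcessProp}
Under the hypotheses of Theorem \ref{LocalThm}, the set $M_R=f^{-1}(B_R(p))$ satisfies
\begin{equation}\label{ExcessEqn}
|M_R|=kV_m(R)+\int_{M_R}\Big(2(\psi_R+2u\psi_R')s+4\psi_R'v\Big)\,dV.
\end{equation}
\end{prop}

\begin{proof}
On $M\setminus f^{-1}(p)$, let $X$ be the vector field equal to $\psi_R(u)\nabla u$ on $M_R$ and to zero elsewhere. This field is locally Lipschitz. When $R<\frac\pi2$, this is because $\psi_R$ extends smoothly to $u=\cos^2R$ and vanishes there. When $R=\frac\pi2$, it is because $\psi_R$ extends smoothly to $u=0$, while $\nabla u=0$ wherever $u=0$ by Proposition \ref{IdentityProp}. In either case $X$ vanishes on $\partial M$, and $\Div X=0$ almost everywhere outside $M_R$. On $M_R\setminus f^{-1}(p)$, Corollary \ref{DivCor} gives
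$$
\Div X=1-\mathcal{E}_{\psi_R}.
$$

Let $r=\dist(f(\cdot),p)$. As $\nabla u=-2\sin r\cos r\,\nabla r$, we have on $M_R\setminus f^{-1}(p)$ that
$$
X=-\frac{1}{\sin^{m-1}r}\left(\int_r^R\sin^{m-1}t\,dt\right)\nabla r.
$$
Remove from $M$ the intrinsic balls of radius $\epsilon$ about the $k$ preimages of $p$, and call the result $M^\epsilon$. Since $f$ is an isometric immersion, on the boundary of each of these balls $r/\epsilon\to1$ uniformly as $\epsilon\to0$, and the derivative of $r$ along the outward conormal of $M^\epsilon$ tends uniformly to $-1$. The flux of $X$ through each of them therefore tends to $V_m(R)$. By the divergence theorem,
$$
\lim_{\epsilon\to0}\int_{M_R\cap M^\epsilon}(1-\mathcal{E}_{\psi_R})\,dV=kV_m(R).
$$
As $\mathcal{E}_{\psi_R}\geq0$, monotone convergence yields \eqref{ExcessEqn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LocalThm}]
The integrand in \eqref{ExcessEqn} is non-negative.
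\end{proof}

\subsection{Rigidity of the minimizers}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $p$ have $k$ preimages. Theorem \ref{LocalThm} with $R=\frac\pi2$ gives
$$
|M|\geq|M_{\pi/2}|\geq kV_m(\tfrac\pi2)=k|\RP^m|.
$$
A covering of a totally geodesic $\RP^m$ gives equality.

Conversely, suppose that equality holds. As $\psi_{\pi/2}$ and $\psi_{\pi/2}'$ are positive, \eqref{ExcessEqn} forces $s=v=0$ on $M_{\pi/2}$. By Proposition \ref{IdentityProp} and \eqref{AmbientGradEqn},
$$
|\nabla u|^2=4u(1-u)=|\overline\nabla U_p|^2
$$
there. That is, the ambient gradient of the distance to $p$ is tangent to $f$ on $M_{\pi/2}\setminus f^{-1}(p)$.

Fix $x_0\in f^{-1}(p)$ and let $T=df(T_{x_0}M)$. For small $\delta$, the component $D$ of $f^{-1}(B_\delta(p))$ containing $x_0$ is embedded and contains no other preimage of $p$. The integral curves of $-\nabla r$ in $D\setminus\{x_0\}$ stay in $D$ and end at $x_0$, and $f$ maps them to geodesics of $\CP^n$. These geodesics lie in $f(D)$, so they arrive at $p$ tangent to $T$. Hence $f(D)$ is an open subset of the totally geodesic $\RP^m=\exp_p(T)$.

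Minimal immersions into $\CP^n$ are real analytic and $M$ is connected, so $f(M)\subset\RP^m$. Thus $f:M\to\RP^m$ is a local isometry of closed manifolds, and so it is a covering.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ConeCor}]
By Lemma \ref{LiftLem}, $\Pi|_\Lambda$ is an isometric, totally real minimal immersion, and some point has $k$ preimages under it. Theorem \ref{LocalThm} with $R=\frac\pi2$ gives $|\Lambda|\geq k|\RP^m|=\frac k2|\Sph^m|$.
\end{proof}

\section{The heat kernel and the volume gap}

Both arguments in this section follow the scheme of Cheng-Li-Yau \cite{CLY}. The additional ingredients are Corollary \ref{DivCor}, Proposition \ref{MultProp}, and the convexity of $P_m$ in the variable $\cos^2r$.

\begin{proof}[Proof of Theorem \ref{HeatThm}]
Fix $y\in M$, take $p=f(y)$, and set $F(t,x)=P_m(t,u(x))$. The heat equation on $\RP^m$ reads $\partial_tP_m=\mathcal{D}(\partial_uP_m)$. By Lemma \ref{HeatLem}, the function $\psi=\partial_uP_m(t,\cdot)$ and its derivative are positive on $[0,1]$. Hence Corollary \ref{DivCor} gives
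$$
(\partial_t-\Delta)F=\mathcal{E}_\psi\geq0\quad\mbox{on }(0,\infty)\times M.
$$
It follows that, for fixed $x$ and $t$, the function
$$
I(\tau)=\int_MH_M(t-\tau,x,x')F(\tau,x')\,dV(x')
$$
is non-decreasing on $(0,t)$. Moreover, $I(\tau)\to F(t,x)$ as $\tau\to t$.

Let $\rho(x')$ be the intrinsic distance from $x'$ to $y$. As $f$ does not increase distances and $P_m$ is increasing in $u$,
$$
F(\tau,x')\geq P_m(\tau,\cos^2\rho(x'))\quad\mbox{when }\rho(x')\leq\tfrac\pi2.
$$
In normal coordinates at $y$, the volume elements of $M$ and $\RP^m$ differ by a factor $1+O(\rho^2)$. Hence the right-hand side, restricted to a small ball about $y$, converges to the Dirac mass at $y$ as $\tau\to0$. As $F$ and $H_M$ are positive,
$$
F(t,x)\geq\liminf_{\tau\to0}I(\tau)\geq H_M(t,x,y).\qedhere
$$
\end{proof}

Setting $x=y$ and integrating gives a comparison of the spectra:
\begin{equation}\label{TraceEqn}
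\sum_{l\geq0}e^{-\lambda_l(M)t}\leq|M|P_m(t,1)=\frac{|M|}{|\RP^m|}\sum_{l\geq0}e^{-\lambda_l(\RP^m)t}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{GapThm}]
Set
$$
d=\tfrac12n(n+3),\qquad j=\tfrac12n(n+1)-\dim\mathfrak{g},\qquad q=e^{-2(n+1)t}.
$$
By Proposition \ref{MultProp}, $j\geq n-1$ and the eigenvalue $2(n+1)$ of $M$ has multiplicity at least $d+j$. The left-hand side of \eqref{TraceEqn} is therefore at least $1+(d+j)q$.

The eigenspaces of $\RP^n$ are the spaces $\mathcal{H}_{2l}$ of spherical harmonics of even degree, with eigenvalues $2l(2l+n-1)\geq2l(n+1)$. The space $\mathcal{H}_2$ has dimension $d$. The polynomials of degree at most $l$ in its elements span $\mathcal{H}_0\oplus\cdots\oplus\mathcal{H}_{2l}$, so $\mathcal{H}_{2l}$ is a quotient of the $l$th symmetric power of $\mathcal{H}_2$. Hence,
$$
\sum_{l\geq0}e^{-\lambda_l(\RP^n)t}\leq\sum_{l\geq0}\binom{d+l-1}{l}q^l=(1-q)^{-d}.
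$$
Combining these estimates with Bernoulli's inequality gives, for every $q\in(0,1)$,
$$
\frac{|M|}{|\RP^n|}\geq\big(1+(d+j)q\big)(1-dq)=1+jq-d(d+j)q^2.
$$
The choice $q=\frac{j}{2d(d+j)}$ yields
$$
\frac{|M|}{|\RP^n|}\geq1+\frac{j^2}{4d(d+j)}.
$$
The right-hand side is increasing in $j$, and its value at $j=n-1$ is the first bound claimed. When $\mathfrak{g}=0$ it equals
$$
1+\frac{(n+1)^2}{8(n+2)(n+3)}\geq1+\frac{9}{160}>\frac{19}{18}.\qedhere
$$
\end{proof}

\appendix
\section{Radial Functions on Real Projective Space}

Here we verify the sign conditions of Corollary \ref{DivCor} for the two functions used above.

\begin{lem}\label{PsiLem}
On $(\cos^2R,1)$, the function $\psi_R$ of \eqref{PsiEqn} satisfies
$$
\mathcal{D}\psi_R=1,\qquad\psi_R>0\quad\mbox{and}\quad\psi_R'>0.
$$
It extends smoothly to $u=\cos^2R$, and it vanishes there when $R<\frac\pi2$.
\end{lem}

\begin{proof}
The equation is immediate from \eqref{RadialEqn}. Substituting $\cos t=\tau\cos r$ in \eqref{PsiEqn} gives
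$$
\psi_R(u)=\frac12\int_{\cos R/\sqrt u}^1\left(\frac{1-\tau^2u}{1-u}\right)^{\frac m2}\frac{d\tau}{1-\tau^2u}.
$$
For $0<\tau<1$, both factors of the integrand are positive and have positive derivative in $u$. The lower limit of integration is non-increasing in $u$, and is zero when $R=\frac\pi2$. The remaining claims can be read off from this formula.
\end{proof}

\begin{lem}\label{HeatLem}
For each $t>0$, $P_m(t,u)$ is the restriction to $[0,1]$ of an entire function of $u$ whose Taylor coefficients at $0$ are positive.
\end{lem}

\begin{proof}
Write the heat kernel of $\Sph^m$, at two points a distance $r$ apart, as $S_m(t,\cos r)$. For $m\geq2$, its expansion in Gegenbauer polynomials is
$$
S_m(t,c)=\frac{1}{|\Sph^m|}\sum_{l\geq0}e^{-l(l+m-1)t}\,\frac{2l+m-1}{m-1}\,C_l^{(\frac{m-1}{2})}(c).
$$
For $m=1$ one has $S_1(t,c)=\frac1{2\pi}\big(1+2\sum_{l\geq1}e^{-l^2t}T_l(c)\big)$, where $T_l$ are the Chebyshev polynomials. These polynomials grow at most exponentially in $l$ on compact subsets of $\mathbb{C}$, so $S_m(t,\cdot)$ is entire.

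Differentiating term by term, using $\frac{d}{dc}C_l^{(\alpha)}=2\alpha C_{l-1}^{(\alpha+1)}$, $T_l'=lC_{l-1}^{(1)}$ and $(m+1)|\Sph^{m+2}|=2\pi|\Sph^m|$, gives the classical recursion (see also \cite{NSS})
$$
\partial_cS_m(t,c)=2\pi e^{-mt}S_{m+2}(t,c).
$$
As heat kernels are positive, it follows by induction that every derivative of $S_m(t,\cdot)$ at $c=0$ is positive. Finally,
$$
P_m(t,u)=S_m(t,\sqrt u)+S_m(t,-\sqrt u)=2\sum_{l\geq0}\frac{\partial_c^{2l}S_m(t,0)}{(2l)!}\,u^l.\qedhere
$$
\end{proof}

\end{document}
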